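\documentclass[twoside,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\cS{\mathcal S}
\def\cR{\mathcal R}
\def\cE{\mathcal E}
\def\cD{\mathcal D}
\def\eps{\varepsilon}
\def\dx{\partial_x}
\def\hf{\tfrac12}
\def\dv{\operatorname{div}}

\begin{document}

\title[Spectral accuracy beyond the critical time]{Spectral accuracy beyond the critical time:\\ On the spectral viscosity method\\ after the formation of shocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Fourier method for a nonlinear conservation law is spectrally accurate until shocks form, and unstable afterwards. Spectral viscosity (SV) restores convergence. It has long been expected that it also preserves the accuracy, but the known error bounds after shock formation are at most of first order.

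We prove that spectral accuracy survives the shocks. For Burgers' equation with arbitrary smooth data, and for SV of any order $2r$ with a smooth symbol, the pointwise error decays faster than every power of $1/N$ outside a set of measure $O(N^{-\gamma})$. Nothing is assumed about the number, strength or interaction of the shocks. When the solution is piecewise smooth, a local post-processing recovers the shock positions, and the whole solution in $L^1$, to any order. On the way we prove that the hyper-SV approximations are uniformly bounded. The results hold for the smooth $2/3$ de-aliasing method with viscosity amplitude $\sim N^{1-2r}$, and for the spectral and pseudo-spectral methods with an arbitrarily small extra power of $N$. The main tool is a relative entropy weighted by an exponential of the primitive of the error. For second-order SV we also prove spectral accuracy for genuinely nonlinear scalar laws in any dimension, along every characteristic which has not met the singular set.
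\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The reason to use a Fourier method is its accuracy: with $N$ modes, a smooth solution is computed with an error $O(N^{-s})$ for every $s$. Solutions of nonlinear conservation laws, however, stay smooth only up to a critical time $T_c$. We ask what remains of this accuracy afterwards, beginning with Burgers' equation
\begin{equation}\label{eq:burgers}
\partial_tu+\hf\dx u^2=0,\qquad u(\cdot,0)=u_0,\qquad x\in\T=\R/2\pi\mathbb Z .
\end{equation}

Bardos and Tadmor \cite{BT15} showed that the spectral and the $2/3$ de-aliased Fourier methods converge spectrally for $t<T_c$, and develop spurious oscillations for $t>T_c$. The remedy they discuss is the \emph{spectral viscosity} (SV) method \cite{Tad89,MT89,Tad93b}, in which a dissipation of order $2r$ acts on the high modes only. Two questions about this method have remained open.

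The first is \emph{stability}. For hyper-SV, $r>1$, convergence to the entropy solution was proved under the assumption that the approximations remain uniformly bounded \cite{Tad93b,Tad04}. The bound itself is listed as open in \cite[\S7]{BT15}.

The second is \emph{accuracy}. For linear equations with discontinuous data, high-order information survives in the computed solution and can be extracted \cite{MMO78,ML78,AGT86}. Lax \cite{Lax78} argued that high-order methods should retain such information in nonlinear problems as well, and computations with SV support this view \cite{SW95,GS97}. The linear proofs rest on the accuracy of the moments, which is lost in the nonlinear case \cite{SW95}. To our knowledge, the error bounds available for SV after $T_c$ are restricted to $r=1$ and are at most of first order \cite{Tad93a}.

We address both questions with one estimate, derived in section \ref{sec:weight}. Let $h_N$ be a primitive of the SV solution $u_N$, and let $\psi$ be a smooth solution of $\psi_t+\hf\psi_x^2=0$ which initially lies below $h_N$. We measure the error by
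\[
\int e^{-\lambda(h_N-\psi)}\,(u_N-\psi_x)^2\,dx .
\]
The weight moves with the numerical solution and suppresses the shocks, so there is no need to locate them. Its evolution produces a quartic term with a good sign, which compensates for the lack of a maximum principle.

In section \ref{sec:bound} we use this estimate to prove the uniform bound
\[
\|u_N(\cdot,0)\|_{L^\infty}\le M\quad\Longrightarrow\quad\sup_{t\ge0}\|u_N(\cdot,t)\|_{L^\infty}\le C_0M ,
\]
and with it the convergence to the entropy solution. Section \ref{sec:accuracy} contains our main result, theorem \ref{thm:main}. For every $u_0\in C^\infty$, on every bounded time interval,
\[
|u_N(x,t)-u(x,t)|\le C_sN^{-s}\qquad\text{for all } s,
\]
at all points whose characteristic survives for a further time $N^{-\gamma}$. Here $\gamma>0$ does not depend on $s$, and the excluded points have measure $O(N^{-\gamma})$. When $u(\cdot,t)$ is piecewise smooth, the missing part can be filled in from $u_N(\cdot,t)$ alone: corollary \ref{cor:post} produces $\widetilde u_N$ with
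\[
\|\widetilde u_N-u(\cdot,t)\|_{L^1(\T)}\le C_sN^{-s}.
\]
In section \ref{sec:multi} we treat general fluxes in several dimensions, for $r=1$, by a different argument.

Several ingredients have a history. The relative entropy method is due to Dafermos and DiPerna \cite{Daf79,DiP79}. The quartic term is the one behind Tartar's compactness theorem \cite{Tar79}. De Lellis, Otto and Westdickenberg \cite{DOW04} exploited it on sublevel sets of the primitive, to show that a single entropy selects the viscosity solution. Our weight, which has the Cole--Hopf form, turns their mechanism into an error estimate. Pointwise first-order bounds for viscous approximations of piecewise smooth solutions were obtained with other weights in \cite{TT99}. The descent through scales in section \ref{sec:bound} is in the spirit of \cite{AL87}, and the recovery of shock positions follows Harten's subcell resolution \cite{Har89}.

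\subsection{Spectral viscosity}
Fix an integer $r\ge1$ and put $\Lambda:=(-\dx^2)^r$. Let $\cR$ be the Fourier multiplier $\chi(k/m)$, where $\chi\in C_c^\infty(\R)$ is even, $0\le\chi\le1$, and $\chi=1$ near the origin. The SV approximation is the trigonometric polynomial governed by
\begin{equation}\label{eq:SV}
\partial_tu_N+\hf\dx\Pi_N[u_N^2]=-\eps\Lambda(I-\cR)u_N,
\end{equation}
with parameters
\[
\eps=\beta N^{1-2r},\qquad m=N^\theta,\quad\theta>0,\qquad \eps m^{2r}\lesssim1 .
\]
We consider two cases.
\begin{itemize}
\item[(A)] \emph{The $2/3$ method.} Here $\beta$ is a constant and $\Pi_N=\cS$ is the multiplier $\sigma(k/N)$, where $\sigma\in C^\infty(\R)$ is even, $\sigma(\xi)=1$ for $|\xi|\le\frac13$ and $\sigma(\xi)=0$ for $|\xi|\ge\frac23$. This is the form which the de-aliased pseudo-spectral method takes for its smoothed solution \cite[\S3.2]{BT15}.
\item[(B)] \emph{The spectral and pseudo-spectral methods.} Here $\Pi_N$ is the Fourier projection, or the trigonometric interpolant at $2N+1$ equidistant points, and $\beta=N^\alpha$ with any fixed $0<\alpha<1$.
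\end{itemize}
The initial data are assumed to satisfy
\begin{equation}\label{eq:data}
\|u_N(\cdot,0)\|_\infty\le M,\qquad \|\dx^ju_N(\cdot,0)\|_\infty\le C_jm^j\quad(j\ge1).
\end{equation}
This covers $\Pi_Nu_0$ for smooth $u_0$, and $\cR u_0$ for bounded $u_0$.

The combination of a sharp cutoff with constant $\beta$, which is the version displayed in \cite[\S7]{BT15}, is not covered: its truncation error has slowly decaying tails. We make no claim for systems, where errors created at a shock can leave it along another characteristic family \cite{ES98}.

Throughout, $N$ is large. A quantity is called \emph{negligible} if it is $O(N^{-s})$ for every $s$, uniformly in the other variables.

\subsection{The Hopf--Lax formula}
For Lipschitz $G$ set
\[
Q_tG(x):=\min_y\Big\{G(y)+\frac{(x-y)^2}{2t}\Big\}.
\]
The semigroup $Q_t$ preserves order, and commutes with translations and with the addition of constants. Hence it increases neither uniform distances nor Lipschitz constants. Moreover, $(Q_tG)''\le1/t$.

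If $h_0'=u_0$, the entropy solution of \eqref{eq:burgers} is $u=h_x$, where $h(\cdot,t)=Q_th_0$. It satisfies $h_t=-\hf u^2$ and, for smooth data, $u_x\le\max u_0'$.

\section{SV method on the viscous scale: regularity and truncation errors}\label{sec:scale}

Let $V\ge M$ be a velocity, to be fixed in section \ref{sec:bound}, and set
\[
\ell:=(\eps/V)^{\frac1{2r-1}},\qquad K:=N\ell=(\beta/V)^{\frac1{2r-1}},\qquad \mu:=m\ell .
\]
We assume $K\ge1$. The viscous length $\ell$ is of the order of a negative power of $N$, and
\begin{equation}\label{eq:mu}
\ell\le\mu,\qquad \mu^{2r}\lesssim\ell .
\end{equation}
In the \emph{viscous variables}, $U(x,t):=V^{-1}u_N(\ell x,\ell t/V)$, the method reads
\begin{equation}\label{eq:U}
U_t+\hf\dx\Pi_N[U^2]+\Lambda U=\Lambda\cR U .
\end{equation}
The period is now $2\pi/\ell$, and $\cS$, $\cR$ have the symbols $\sigma(\xi/K)$, $\chi(\xi/\mu)$. We work on a time interval on which
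\begin{equation}\label{eq:boot}
|U(x,t)|\le1,\qquad 0\le t\le t_* .
\end{equation}
In sections \ref{sec:scale}--\ref{sec:bound}, constants depend only on $r,\sigma,\chi$ and on their subscripts. How large $N$ must be may also depend on $V,\beta,\alpha,\theta$ and on the constants in \eqref{eq:data}. Nothing depends on $t_*$.

\begin{lemma}[{\bf Regularity}]\label{lem:reg}
Under \eqref{eq:boot}, $\|\dx^jU\|_\infty\le C_j$ for every $j$. In case {\rm(B)}, $(I-\Pi_N)[U^2]$ and each of its $x$-derivatives are negligible.
\end{lemma}

\begin{proof}
Put $L=1$ in case (A) and $L=\log N$ in case (B). The bound on the Lebesgue constants, combined with the inequalities of Jackson and Bernstein, gives
\begin{equation}\label{eq:jackson}
\|\dx^i(I-\Pi_N)G\|_\infty\le C_jLK^{i-j}\|\dx^jG\|_\infty,\qquad 0\le i\le j .
\end{equation}
Let $Z:=\sup_{t\le t_*}\|\dx^jU\|_\infty$. By interpolation $\|\dx^j(U^2)\|_\infty\le C_jZ$, and by \eqref{eq:data} $\|\dx^jU(\cdot,0)\|_\infty\le1$ for large $N$.

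The operator $\dx^ie^{-t\Lambda}$ has norm at most $C_it^{-i/2r}$ on $L^\infty$. Duhamel's formula on $[(t-\vartheta)_+,t]$, with $\vartheta\le1$, therefore yields
\[
Z\le C_j\vartheta^{-j/2}+C_j\vartheta^{1/2}LZ .
\]
Choosing $\vartheta=(2C_jL)^{-2}$ we find $Z\le C_jL^j$, which settles case (A).

In case (B), $K$ is of the order of a positive power of $N$. Since $j$ is arbitrary, \eqref{eq:jackson} shows that the truncation error and its derivatives are negligible. We may then repeat the argument with $U^2$ in place of $\Pi_N[U^2]$, which removes the factor $L$.
\end{proof}

In case (A) the truncation error is not small at a shock, but it is controlled locally by the dissipation. By a \emph{$\lambda$-average} we mean a positive measure of mass at most one, supported in $[-1/\lambda,1/\lambda]$.

\begin{lemma}[{\bf Truncation error of the $2/3$ method}]\label{lem:trunc}
In case {\rm(A)}, under \eqref{eq:boot},
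\[
\hf(I-\cS)[U^2]=\dx^{r-1}q=\dx^2p,\qquad |p|\le C .
\]
Moreover, let $U=b+v$, where $b$ is bounded with all its derivatives. For $0<\lambda\le1$ there is a $\lambda$-average $\kappa$ such that, for every $J\ge1$,
\begin{equation}\label{eq:q}
|q|\le \frac CK\,\kappa*|\dx^rv|+C_J\big(\lambda^J\|\dx^rv\|_\infty+\|\dx^Jb\|_\infty\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $G\mapsto G^\sharp$ be the multiplier $1-\sigma(4\xi/K)$. The spectrum of $(U-U^\sharp)^2$ lies in $|\xi|\le K/3$, so
\begin{equation}\label{eq:para}
(I-\cS)[U^2]=(I-\cS)\big[(2U-U^\sharp)U^\sharp\big].
\end{equation}
For $j\ge0$, the function $(1-\sigma(\xi))(i\xi)^{-j}$ is the Fourier transform of a finite measure with rapidly decaying tails. Indeed, this is clear for $j=0$, and since all moments of that measure vanish, its successive primitives decay rapidly too. Thus $I-\cS$ and $G\mapsto G^\sharp$ can each be written as $K^{-j}\dx^j$ composed with convolution by a measure. The total variation of this measure is at most $C_j$, and outside $[-\varrho,\varrho]$ it is at most $C_{j,J}\varrho^{-J}$, uniformly in $K\ge1$.

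Taking $j=r-1$ and $j=2$ in \eqref{eq:para} defines $q$ and $p$. Next write $U^\sharp=v^\sharp+b^\sharp$, and take $j=r$ for $v^\sharp$ and $j=J$ for $b^\sharp$. Splitting the resulting measure at $|x|=1/\lambda$ gives \eqref{eq:q}.
\end{proof}

To treat both cases together, put $R_0:=0$ in case (A). In case (B) put $q=p:=0$ and $R_0:=\hf(I-\Pi_N)[U^2]$. By \eqref{eq:U} there is a function $H$, unique up to a constant, such that
\begin{equation}\label{eq:H}
H_x=U,\qquad H_t+\hf U^2+\Lambda H=\dx^{r-1}q+g,\qquad g:=\Lambda\cR H+R_0 .
\end{equation}
Since $\Lambda\cR H=(-1)^r\dx^{2r-1}\cR U$,
\begin{equation}\label{eq:g}
|g|\le C\mu,\qquad |g_x|\le C\mu^2 .
\end{equation}
The corresponding primitive of $u_N$ is $h_N(x,t):=V\ell\,H(x/\ell,Vt/\ell)$.

\section{Relative entropy with a Cole--Hopf weight}\label{sec:weight}

We compare $H$ with a smooth function $\psi$ on the line. Set $b:=\psi_x$, $w:=H-\psi$ and $v:=w_x=U-b$. By \eqref{eq:H},
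\begin{equation}\label{eq:w}
w_t+bv+\hf v^2+\Lambda w=\dx^{r-1}q+f,\qquad f:=g-\Lambda\psi-(\psi_t+\hf\psi_x^2).
\end{equation}
Given a constant $\lambda>0$ and smooth functions $\varphi(x,t)$ and $\eta(t)>0$, define
\[
W:=e^{-\lambda(w+\varphi)},\qquad \cE(t):=\int_\R W\,(v^2+\eta^2)\,dx,\qquad \Phi(t):=\|\varphi_x(\cdot,t)\|_{C^{r-1}} .
\]
We assume that $W$ decays exponentially as $|x|\to\infty$, and that $v,b,q,f,\varphi_x,\varphi_t$ are bounded with all their $x$-derivatives. This justifies the integrations by parts below.

\begin{lemma}[{\bf Weighted entropy inequality}]\label{lem:key}
For every $B\ge1$ there are $c_0,\lambda_0\in(0,1)$ and $C$, depending only on $B$ and $r$, with the following property. Let $\lambda\le\lambda_0$. Assume that for a function $\omega(t)$ and two $\lambda$-averages $\kappa,\kappa'$:
\begin{itemize}
\item[(i)] $\|v\|_{C^r}\le B$, \ $\Phi\le1$, \ and \ $\varphi_t+b\varphi_x\ge2\varphi_x^2$;
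\item[(ii)] each of \ $|b_x|$, \ $\lambda^2\Phi^2$, \ $\eta^2$, \ $\dot\eta/\eta$, \ $-\lambda f$ \ is at most $\omega$;
\item[(iii)] $|q|\le c_0\,\kappa*|\dx^rv|+\sqrt\omega\,\eta$ \ and \ $|f_x|\le\omega\,(\kappa'*|v|+\eta)$.
\end{itemize}
Then $\dot\cE\le C\omega\,\cE$.
\end{lemma}

\begin{proof}
Let $D:=\partial_t+b\dx$, $z:=q-(-1)^r\dx^rv$ and $E:=\dx^{r-1}z+f$. Then \eqref{eq:w} gives
\begin{equation}\label{eq:Dw}
Dw=-\hf v^2+E,\qquad Dv=-vv_x-b_xv+E_x .
\end{equation}
We use $\frac d{dt}\int G=\int(DG+b_xG)$ and
\[
-2\int Wv^2v_x=-\tfrac23\lambda\int W(v+\varphi_x)v^3 .
\]
Together with (ii) and $D\varphi\ge0$, they yield
\begin{align*}
\dot\cE\le{}&-\lambda\int W\Big(\frac{v^4}6+\frac23\varphi_xv^3+v^2D\varphi\Big)\\
&+\int W\big(2vE_x-\lambda(v^2+\eta^2)E\big)+C\omega\cE=:\mathcal I_1+\mathcal I_2+C\omega\cE .
\end{align*}
The form $\frac1{12}v^2+\frac23\varphi_xv+2\varphi_x^2$ is nonnegative. Hence, by (i),
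\begin{equation}\label{eq:I1}
\mathcal I_1\le-\frac\lambda{12}\int Wv^4 .
\end{equation}

We turn to $\mathcal I_2$. Since $|\dx\log W|\le(B+1)\lambda$, the weight changes by a bounded factor over distances $1/\lambda$. Convolution with a $\lambda$-average is therefore bounded on $L^2(W\,dx)$. By (ii) and (iii), $f$ contributes at most $C\omega\cE$ to $\mathcal I_2$, and
\begin{equation}\label{eq:q2}
\int Wq^2\le Cc_0^2\,\cD+2\omega\cE,\qquad \cD:=\int W|\dx^rv|^2 .
\end{equation}
After integration by parts, the contribution of $z$ is
\[
(-1)^r\!\int z\Big(2\dx^r(Wv)+\lambda\dx^{r-1}\big(W(v^2+\eta^2)\big)\Big)=:2(-1)^r\!\int Wz\,\dx^rv+\int Wz\,G .
\]
The first term on the right is at most $-\cD+\int Wq^2$. The second is at most $\frac14\cD+\frac14\int Wq^2+2\int WG^2$.

Put $|v|_*:=\sum_{j<r}|\dx^jv|$. For $1\le j\le r$ we have $|\dx^jW|\le C\lambda(|v|_*+\Phi)W$, so that
\[
|G|\le C\lambda\big(|v|_*^2+\Phi|v|_*+\eta^2\big).
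\]
On a unit interval $I$,
\[
\sup_I|v|_*\le C\big(\|v\|_{L^2(I)}+\|\dx^rv\|_{L^2(I)}\big),\qquad \|\dx^rv\|_{L^2(I)}\le B .
\]
Summation over unit intervals gives $\int W|v|_*^4\le C(\int Wv^4+\cD)$ and $\int W|v|_*^2\le C(\cE+\cD)$. It follows that
\[
\int WG^2\le C\lambda^2\Big(\int Wv^4+\cD\Big)+C\omega\cE .
\]
Collecting these bounds with \eqref{eq:I1} and \eqref{eq:q2},
\[
\dot\cE\le-\Big(\frac\lambda{12}-C\lambda^2\Big)\int Wv^4-\Big(\frac34-Cc_0^2-C\lambda^2\Big)\cD+C\omega\cE .
\]
Both brackets are positive when $c_0$ and $\lambda_0$ are small.
\end{proof}

We use the lemma three times, always with $\|b\|_{C^r}$ bounded by a constant which depends only on $r$. We fix $B$ accordingly, by lemma \ref{lem:reg}. We then fix $K_0\ge1$ so that the coefficient $C/K$ in \eqref{eq:q} is at most $c_0$ for $K\ge K_0$, and we assume $K\ge K_0$ from now on.

We also fix a parabola with truncated slope, namely an even function $\Psi\in C^\infty(\R)$ with
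\begin{equation}\label{eq:Psi}
\Psi(\xi)=\hf\xi^2\ \ (|\xi|\le2),\qquad 0\le\Psi''\le1,\qquad \Psi''(\xi)=0\ \ (|\xi|\ge3).
\end{equation}

\section{SV method for Burgers equation: uniform boundedness}\label{sec:bound}

\begin{theorem}[{\bf Stability and convergence of the hyper-SV method}]\label{thm:bound}
There are constants $\beta_0,C_0$, depending only on $r,\sigma,\chi$, with the following property. Let $u_N$ solve \eqref{eq:SV}, \eqref{eq:data}, either in case {\rm(A)} with $\beta\ge\beta_0M$, or in case {\rm(B)}. Then, for all large $N$,
\[
\sup_{t\ge0}\|u_N(\cdot,t)\|_\infty\le C_0M .
\]
If moreover $u_N(\cdot,0)\rightharpoonup u_0$, then $u_N$ converges in $L^2_{loc}(\T\times[0,\infty))$ to the entropy solution of \eqref{eq:burgers}.
\end{theorem}

We first show that $H$ obeys the Hopf--Lax formula up to a slowly growing error.

\begin{lemma}[{\bf Approximate Hopf--Lax formula}]\label{lem:HL}
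Under \eqref{eq:boot}, for $0\le t_0<t_0+\tau\le t_*$,
\begin{equation}\label{eq:HL}
\|H(\cdot,t_0+\tau)-Q_\tau H(\cdot,t_0)\|_\infty\le C\big((1+\tau)^{1/4}+\mu^{3/4}\tau\big).
\end{equation}
\end{lemma}

\begin{proof}
It suffices to treat $\tau\le1/\mu$, since a longer interval splits into at most $2\mu\tau$ such steps and the errors add. We shift time so that $t_0=0$.

\emph{Upper bound.} Fix $x,y$ and let $c:=(x-y)/\tau$. With $\rho$ the standard Gaussian density, set
\[
\overline H(t):=\int\rho(\xi)\,H(y+ct+\varrho\,\xi,t)\,d\xi,\qquad \varrho(t):=\sqrt{1+\min(t,\tau-t)} .
\]
By \eqref{eq:H}, \eqref{eq:g} and $\dx^{r-1}q=\dx^2p$,
\begin{align*}
\frac{d\overline H}{dt}&\le\frac{c^2}2-\frac12\int\rho\,(U-c)^2+\int\big(|\dot\varrho\,\xi|\rho+\varrho^{1-2r}|\rho^{(2r-1)}|\big)|U-c|+C(\varrho^{-2}+\mu)\\
&\le\frac{c^2}2+C(\varrho^{-2}+\mu),
\end{align*}
where we used $|\dot\varrho|\le1/\varrho$. At both endpoints $\varrho=1$, and $H$ is $1$-Lipschitz in $x$. Hence
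\[
H(x,\tau)\le H(y,0)+\frac{(x-y)^2}{2\tau}+C\log(2+\tau).
\]

\emph{Lower bound.} We estimate $H(0,\tau)$; other points are treated by translation. Let $T:=\tau+1$ and $c_*:=Q_TH(\cdot,0)(0)$. Since $H$ is $1$-Lipschitz, $c_*\ge Q_\tau H(\cdot,0)(0)-\frac12$. We apply lemma \ref{lem:key} on $[0,\tau]$ with
\begin{gather*}
\psi=c_*-(T-t)\Psi(\xi),\qquad\xi=\frac x{T-t},\\
\varphi=0,\qquad \lambda=\lambda_0T^{-1/5},\qquad \eta=\frac1{T-t},\qquad \omega=C\eta .
\end{gather*}
Here $b=-\Psi'(\xi)$, so $|\dx^jb|\le C_j\eta^j$. Moreover,
\[
f_0:=-(\psi_t+\hf\psi_x^2)=\xi\Psi'-\Psi-\hf(\Psi')^2 .
\]
This function vanishes for $|\xi|\le2$. It is nonnegative, because its derivative $\Psi''(\xi-\Psi')$ has the sign of $\xi$. For $|\xi|\ge2$ we have $|b|\ge2$, hence $|v|\ge1$, and therefore $|\dx f_0|\le C\eta|v|$ everywhere.

Since $\mu\le2\eta$, the remaining part of $f$ satisfies $|f-f_0|\le C\eta$ and $|\dx(f-f_0)|\le C\eta^2$. The last term of \eqref{eq:q}, with $J=10$, is at most $C\eta^2$. Finally, $w$ grows linearly as $|x|\to\infty$. All hypotheses thus hold, and $\cE(\tau)\le T^C\cE(0)$.

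By the definition of $c_*$, $w(x,0)\ge0$ for $|x|\le2T$. Comparing slopes, we get $w(x,0)\ge(|x|-2T)_+$, so that $\cE(0)\le CT$. Now $\eta(\tau)=1$ and $w$ is $4$-Lipschitz, whence
\[
e^{-\lambda w(0,\tau)}\le C\cE(\tau)\le CT^C .
\]
We conclude that $H(0,\tau)-c_*=w(0,\tau)\ge-CT^{1/5}\log(1+T)\ge-CT^{1/4}$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:bound}]
Let $a$ be a large constant, to be chosen; the constants below do not depend on it. Set $V:=a^{3/2}M$, so that $|U(\cdot,0)|\le a^{-3/2}$. The condition $K\ge K_0$ holds in case (A) with $\beta_0:=K_0^{2r-1}a^{3/2}$, and in case (B) for large $N$. We show that \eqref{eq:boot} implies $|U|\le\frac12$ on $[0,t_*]$. By continuity, this gives global existence and the bound with $C_0=a^{3/2}$.

\emph{Step 1. Descent through the scales.} We say that $\mathcal P(\delta,d)$ holds if
\[
|H(x,t)-H(y,t)|\le\delta|x-y|+d\qquad\text{for all }x,y\text{ and all }t\le t_* .
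\]
The mean of $U$ is conserved, so $\mathcal P(a^{-3/2},d)$ holds for every $d\ge4\pi/\ell$.

Assume $\mathcal P(\delta,d)$ with $\delta\ge a^{-3/2}$ and $d\ge a$. Let $\tau:=c\min(d^4,d\mu^{-3/4})$. For $c$ small and $a$ large, the right side of \eqref{eq:HL} is at most $d/4$.

If $t\le\tau$, then $H(\cdot,t)$ is within $d/4$ of the $\delta$-Lipschitz function $Q_tH(\cdot,0)$. If $t>\tau$, it is within $d/4$ of $G:=Q_\tau H(\cdot,t-\tau)$. The function $G$ inherits the inequality in $\mathcal P(\delta,d)$, and $G''\le1/\tau$. Moving a distance $y>0$ downhill from a point of differentiability gives
\[
|G'|\,y\le \frac{y^2}{2\tau}+\delta y+d ,
\]
and so $|G'|\le\delta+\sqrt{2d/\tau}$. Consequently,
\[
\mathcal P(\delta,d)\quad\Longrightarrow\quad\mathcal P\big(\delta+Cd^{-3/2}+C\mu^{3/8},\,d/2\big).
\]
We start from $d=2^na\ge4\pi/\ell$ with $n=O(\log N)$, and iterate $n$ times. Since $\mu^{3/8}\log N\to0$, we arrive at
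\begin{equation}\label{eq:P}
\mathcal P(\delta,a)\qquad\text{with}\quad\delta=C_1a^{-3/2}.
\end{equation}

\emph{Step 2. A time of small local energy.} Fix a point, say $(0,t_0)$, and normalize $H(0,t_0)=0$. Put $\tau:=a^4$ and $\varrho:=a/\delta=a^{5/2}/C_1$. By \eqref{eq:P}, $0\le H-Q_tH\le a+\delta^2t/2$. Together with \eqref{eq:HL} this gives, for large $N$,
\begin{equation}\label{eq:Hloc}
|H(x,t)|\le\delta|x|+Ca,\qquad (t_0-\tau)_+\le t\le t_0 .
\end{equation}
Let $\zeta:=\exp(-\sqrt{1+x^2/\varrho^2})$. We claim that at some time $t_1\in[(t_0-\tau)_+,t_0]$,
\begin{equation}\label{eq:goodtime}
\int\zeta\,U^2(x,t_1)\,dx\le C\varrho\,a^{-3}\le Ca^{-1/2}.
\end{equation}
If $t_0<\tau$, take $t_1=0$. Otherwise, integrate \eqref{eq:H} against $\zeta$, and move the derivatives in $\Lambda H$ and $\dx^2p$ onto $\zeta$. By \eqref{eq:Hloc},
\[
\int_{t_0-\tau}^{t_0}\!\int\zeta\,U^2\,dx\,dt\le C\varrho\,\big(a+a\tau\varrho^{-2}+\mu\tau\big)\le C\varrho\,a ,
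\]
and \eqref{eq:goodtime} follows.

\emph{Step 3. Propagation.} We apply lemma \ref{lem:key} on $[t_1,t_0]$ with
\begin{gather*}
\psi=0,\qquad \varphi=2\delta\sqrt{\varrho^2+x^2}+8\delta^2(t-t_1),\\
\lambda=1/a,\qquad \eta^2=1/\tau,\qquad \omega=C/\tau .
\end{gather*}
Hypothesis (i) is clear, and $\lambda^2\Phi^2\le Ca^{-5}$. The conditions on $f=g$ hold for large $N$ by \eqref{eq:g}. The condition on $q$ follows from \eqref{eq:q} with $J=4$.

By \eqref{eq:Hloc}, $W\le C\zeta$ everywhere and $W\ge1/C$ for $|x|\le1$. Therefore
\[
\int_{-1}^1U^2(x,t_0)\,dx\le C\cE(t_0)\le C\cE(t_1)\le C\big(a^{-1/2}+\varrho/\tau\big)\le Ca^{-1/2}.
\]
Since $|U_x|\le C$, we can fix $a$ so large that $|U(0,t_0)|\le\frac12$.

\emph{Step 4. Convergence.} In the original variables, \eqref{eq:HL} shows that $h_N(\cdot,t)-Q_th_N(\cdot,0)\to0$, uniformly for bounded $t$. With the normalization $h_N(0,0)=h_0(0)$, it follows that $h_N\to h$ locally uniformly, and so $u_N\rightharpoonup u$. By \eqref{eq:H}, \eqref{eq:g} and the bound on $p$, we have $\partial_th_N+\hf u_N^2\to0$ in distributions. Hence $u_N^2\rightharpoonup-2h_t=u^2$, and the convergence is strong.
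\end{proof}

\begin{remark}
So far $\cR$ has entered only through \eqref{eq:g} and the boundedness of $\Lambda\cR$ on $L^\infty$. Both remain true if the symbol of $\Lambda\cR$ is $\min(\xi^{2r},\mu^{2r})$, because $(1-\xi^{2r})_+$ and $\min(\xi^{2r},1)/\xi$ belong to $H^1(\R)$ and so have integrable kernels. Theorem \ref{thm:bound} therefore also holds for the viscosity symbol $\eps(k^{2r}-m^{2r})_+$ of \cite[\S7]{BT15}. The smoothness of $\chi$ is needed in the next section.
\end{remark}

\section{SV method for Burgers equation: spectral convergence after shock formation}\label{sec:accuracy}

\subsection{Accuracy away from the shocks}
For $\tau>0$, let $\Omega_\tau(t)$ be the set of points $x$ for which there is a number $c$ with
\begin{equation}\label{eq:Omega}
h(z,t)\ge h(x,t)+c\,(z-x)-\frac{(z-x)^2}{2\tau}\qquad\text{for all }z\in\R .
\end{equation}
Equivalently, $x$ is a minimizer in the formula for $Q_\tau h(\cdot,t)$ at the point $x+c\tau$. These are the points whose characteristic is not absorbed by a shock before time $t+\tau$. If $\|u_0\|_\infty\le M$, then
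\begin{equation}\label{eq:crit}
u_x(\cdot,t)\ge-1/\tau\ \text{ on }\ (x-4M\tau,x+4M\tau)\quad\Longrightarrow\quad x\in\Omega_\tau(t),
\end{equation}
since outside this interval \eqref{eq:Omega} follows from the Lipschitz bound on $h$.

\begin{theorem}[{\bf Spectral convergence beyond the critical time}]\label{thm:main}
Let $u$ be the entropy solution of \eqref{eq:burgers} with $u_0\in C^\infty(\T)$ and $\|u_0\|_\infty<M$. Let $u_N$ solve \eqref{eq:SV} with $u_N(\cdot,0)=\Pi_Nu_0$, either in case {\rm(A)} with $\beta\ge\beta_0M$, or in case {\rm(B)}. Set $\tau:=m^{-1/24}=N^{-\theta/24}$.

For all $s,j\ge0$ and $t_{\max}<\infty$ there is a constant $C$ such that, for large $N$,
\begin{equation}\label{eq:main}
\big|\dx^j(u_N-u)(x,t)\big|+\Big|\int_x^{x'}(u_N-u)(z,t)\,dz\Big|\le CN^{-s}
\end{equation}
whenever $t\le t_{\max}$ and $x,x'\in\Omega_\tau(t)$ with $|x-x'|\le2\pi$. Moreover,
\begin{equation}\label{eq:measure}
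|\T\setminus\Omega_\tau(t)|\le2\pi\|u_0'\|_\infty\,\tau .
\end{equation}
\end{theorem}

\begin{proof}
Rescaling $u$ and $t$, we may assume that $V=1$. Then $M\le\frac14$, and $|u_N|\le1$ for all times by theorem \ref{thm:bound}. Fix $t_0\le t_{\max}$ and $x_0\in\Omega_\tau(t_0)$. Constants may now depend on $u_0$, $t_{\max}$ and the parameters of the scheme, but not on $(x_0,t_0)$. We work in the original variables, except in Step 3.

\emph{Step 1. A smooth solution touching $h$ from below.} Let $y$ be a minimizer for $Q_{t_0}h_0(x_0)$. By \eqref{eq:Omega} and the semigroup property, $y$ is also a minimizer for $Q_{t_0+\tau}h_0(x_0+c\tau)$, and $x_0=y+ct_0$ with $c=u_0(y)$.

We translate the $x$-axis so that $y=0$; this does not affect the estimates of section \ref{sec:scale}. We also normalize $h_0(0)=h_N(0,0)=0$. The minimality of $y$ then reads $h_0(z)\ge cz-z^2/(2t_0+2\tau)$. With $T:=t_0+\tau/2$, it follows that
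\[
G(z):=h_0(z)-cz+\frac{z^2}{2T}\ge c_1\tau z^2 ,\qquad c_1>0.
\]
Thus $G''(0)\ge2c_1\tau$. Since $G'''=u_0''$ is bounded, $G''\ge0$ for $|z|\le c_2\tau$, with some $c_2>0$.

Let $d:=\tau^4$. Let $0\le\vartheta\le1$ be a smooth cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Define $\widetilde G$ by
\[
\widetilde G''=\vartheta(z/d)\,G'',\qquad\widetilde G(0)=\widetilde G'(0)=0 .
\]
It is convex, and $|\widetilde G'|\le C\tau^3$. We claim that $\widetilde G\le G$. For $|z|\le c_2\tau$ this follows from $\widetilde G''\le G''$. For larger $|z|$ it follows from $C\tau^3|z|\le c_1\tau z^2$. With $\Psi$ as in \eqref{eq:Psi}, set
\[
\psi_0(z):=cz-T\,\Psi(z/T)+\widetilde G(z).
\]
For $|z|\le2T$ we have $h_0-\psi_0=G-\widetilde G$. Beyond this interval, $h_0-\psi_0$ increases outwards with slope at least $2-2M-C\tau^3\ge1$. Hence
\begin{equation}\label{eq:psi0}
\psi_0=h_0\ \text{ on }[-d,d],\qquad h_0-\psi_0\ge(|z|-2T)_+ .
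\end{equation}
Furthermore,
\[
|\psi_0'|\le4,\qquad -1/T\le\psi_0''\le C,\qquad |\partial_z^j\psi_0''|\le C_j\tau^{-5j}.
\]

For $t\le t_0$, the derivative of the map $z\mapsto z+t\psi_0'(z)$ is at least $1-t/T\ge\tau/C$. Let $Y(\cdot,t)$ be its inverse. The method of characteristics gives a smooth solution $\psi=Q_t\psi_0$ of $\psi_t+\hf\psi_x^2=0$, with $b:=\psi_x=\psi_0'(Y)$. Each application of $\dx=(1+t\psi_0'')^{-1}\partial_z$ costs at most a factor $C\tau^{-7}$. Thus
\begin{equation}\label{eq:b}
|b_x|\le\frac C{T-t},\qquad |Y_x|\le\frac C\tau,\qquad |\dx^jb|+|\dx^jY|\le C_j\tau^{-7j}\quad(j\ge1).
\end{equation}
By \eqref{eq:psi0} we have $h\ge\psi$. Where $|Y|\le d$ we also have
\[
h\le h_0(Y)+\frac{(x-Y)^2}{2t}=\psi .
\]
Therefore
\begin{equation}\label{eq:contact}
h=\psi\quad\text{and}\quad u=b\qquad\text{on }\{|Y|\le d\}.
\end{equation}

\emph{Step 2. Localization.} Let $0\le\zeta\le1$ be smooth, with $\zeta=0$ on $[-\frac12,\frac12]$ and $\zeta=1$ outside $(-1,1)$. Put
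\[
\varphi:=\tau^{11}(1+t)\,\zeta^2(Y/d).
\]
Then $\varphi_t+b\varphi_x=\tau^{11}\zeta^2$, while $\varphi_x^2\le C\tau^{12}\zeta^2$. So $\varphi_t+b\varphi_x\ge2\varphi_x^2$ for large $N$. Also $|\dx^j\varphi_x|\le C_j\tau^{-11j}$.

\emph{Step 3. The weighted estimate.} We pass to the viscous variables, rescaling $\psi$ and $\varphi$ in the same way as $h_N$. For a given $s\ge1$, we apply lemma \ref{lem:key} with
\[
\lambda=\ell\sqrt m,\qquad \eta=N^{-s},\qquad \omega=\frac{C_2\,\ell}{T-\ell t}.
\]
The constant $C_2$ will not depend on $s$. We check the hypotheses for $N$ large, depending on $s$.

Since $\tau^{-11}\le\sqrt m$, in these variables
\[
|\dx^jb|+|\dx^j\varphi_x|\le C_j\lambda^j\quad(j\ge1),\qquad |\varphi_x|\le C\tau^6,\qquad\lambda=\mu/\sqrt m .
\]
This gives (i), and \eqref{eq:q} with $J$ large gives the condition on $q$. Next, $|b_x|\le\omega$ by \eqref{eq:b}, and both $\lambda^2=\ell\mu$ and $\eta^2$ are at most $\omega$. Finally,
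\begin{equation}\label{eq:f}
f=\Lambda\cR w-\Lambda(I-\cR)\psi+R_0 .
\end{equation}
The last two terms are negligible, together with their $x$-derivatives. Indeed, the viscosity vanishes on the low modes, so that for every $J$
\[
\|(I-\cR)\dx^jb\|_\infty\le C_J\mu^{-J}\|\dx^{j+J}b\|_\infty\le C_{j,J}\,m^{-J/2}.
\]
For the first term of \eqref{eq:f}, \eqref{eq:mu} gives $\lambda|\Lambda\cR w|\le C\lambda\mu^{2r-1}\le C\ell$. Its derivative is $\Lambda\cR v$. The kernel of $\Lambda\cR$ has $L^1$ norm $C\mu^{2r}\le C\ell$ and decays rapidly on the scale $1/\mu$, so its part outside $[-1/\lambda,1/\lambda]$ is negligible. The conditions on $f$ follow.

The integral of $\omega$ over the time interval equals $C_2\log(2T/\tau)$. Thus $\cE$ grows at most by a factor $N^{C}$, with $C$ independent of $s$. In the original variables the weight is
\[
W=\exp\big(-\sqrt m\,(h_N-\psi+\varphi)\big).
\]
At $t=0$ the difference $u_N-u_0$ is negligible. On $[-d,d]$, therefore, $v$ is negligible and $W\le2$. Outside this interval, \eqref{eq:psi0} and $\sqrt m\,\tau^{11}=m^{1/24}$ give
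\[
W\le2\exp\big(-m^{1/24}-(|x|-2T)_+\big).
\]
Hence $\cE(0)\le CN^{1-2s}$. Since $s$ is arbitrary,
\begin{equation}\label{eq:weighted}
\sup_{t\le t_0}\int W\,(u_N-b)^2\,dx\quad\text{is negligible}.
\end{equation}

\emph{Step 4. Removing the weight.} Let $I(t):=\{x:|Y(x,t)|\le d/2\}$. On this interval $\varphi=0$, and its endpoints are at distance at least $\tau^5/C$ from the characteristic $x=ct$. Let $[0,t_1]$ be the largest subinterval of $[0,t_0]$ on which
\begin{equation}\label{eq:cont}
|h_N-\psi|\le m^{-1/2}\qquad\text{on }I(t).
\end{equation}
For $t\le t_1$ we have $W\ge e^{-1}$ on $I(t)$, so $u_N-b$ is negligible in $L^2(I(t))$ by \eqref{eq:weighted}. By interpolation with lemma \ref{lem:reg} and \eqref{eq:b}, it is negligible in every $C^j(I(t))$.

Now consider the term $E=-\Lambda w+\dx^{r-1}q+f$ in \eqref{eq:Dw}. By \eqref{eq:para} and \eqref{eq:f}, up to negligible errors its nonlinear and nonlocal parts involve $v$ through kernels which decay rapidly on a scale at most $C/m\ll\tau^5$. So $E$ is negligible on the line $x=ct$. Integrating the first equation of \eqref{eq:Dw} along this line, we find that $h_N-\psi$ is negligible on it, and hence on all of $I(t)$. This improves \eqref{eq:cont}, and therefore $t_1=t_0$.

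By \eqref{eq:contact}, $h_N-h$ and each of its $x$-derivatives are negligible at $(x_0,t_0)$. The normalizations of $h_N-h$ used for two points at distance at most $2\pi$ differ by an integral of $u_N(\cdot,0)-u_0$ over a bounded interval, which is negligible. This proves \eqref{eq:main}.

\emph{Step 5. The exceptional set.} The map $x\mapsto x+\tau u(x,t)$ sends $\Omega_\tau(t)$ onto $\R$, because every point has a minimizer. It is nondecreasing on $\Omega_\tau(t)$, as one sees by adding \eqref{eq:Omega} for two points. Since $u_x\le\max u_0'$, its Lipschitz constant there is at most $1+\tau\|u_0'\|_\infty$. Comparing measures over one period gives \eqref{eq:measure}.
\end{proof}

\subsection{Post-processing: recovery of the shocks}
The integral in \eqref{eq:main} may extend across shocks. This is the information which determines their positions.

\begin{corollary}[{\bf Global recovery to arbitrary order}]\label{cor:post}
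In the setting of theorem \ref{thm:main}, assume that at a given time $t$ the function $u(\cdot,t)$ has finitely many jumps $x_1,\dots,x_n$, and is $C^\infty$ up to the endpoints between them. For every $s$, the procedure below uses only $u_N(\cdot,t)$ and produces points $\widetilde x_i$ and a function $\widetilde u_N$ with
\[
\max_i|\widetilde x_i-x_i|+\|\widetilde u_N-u(\cdot,t)\|_{L^1(\T)}\le C_sN^{-s}.
\]
\end{corollary}

\begin{proof}
Let $\varrho:=\sqrt\tau$, and let $h_N$ be any primitive of $u_N(\cdot,t)$. By theorems \ref{thm:bound} and \ref{thm:main}, the oscillation of $h_N-h$ over a period is $O(\tau)$. Consider
\[
\Delta(x):=\varrho^{-1}\big(h_N(x+\varrho)-2h_N(x)+h_N(x-\varrho)\big).
\]
It is $O(\varrho)$ at distance more than $\varrho$ from the jumps. At $x_i$ it equals the jump of $u$, up to $O(\varrho)$. For large $N$, the set $\{|\Delta|>\sqrt\varrho\}$ therefore consists of $n$ clusters, the $i$-th lying within $\varrho$ of $x_i$.

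Pick a point $\bar x_i$ in each cluster, and let $I_i:=[\bar x_i-2\varrho,\bar x_i+2\varrho]$. By \eqref{eq:crit}, the endpoints of these intervals and all points outside them belong to $\Omega_\tau(t)$.

Fix $J\ge1$. Let $p_-$ and $p_+$ be the Taylor polynomials of degree $J$ of $h_N$ at the left and right endpoints of $I_i$. Let $h_\pm$ be smooth extensions of $h(\cdot,t)$ from the two sides of $x_i$. By \eqref{eq:main}, on $I_i$ we have
\[
p_\pm'=h_\pm'+O(\varrho^J),\qquad p_+-p_-=h_+-h_-+O(\varrho^{J+1}).
\]
The function $h_+-h_-$ has a simple zero at $x_i$. Thus $p_+-p_-$ has a unique zero $\widetilde x_i\in I_i$, and $|\widetilde x_i-x_i|=O(\varrho^{J+1})$.

On $I_i$ define $\widetilde u_N:=p_-'$ to the left of $\widetilde x_i$, and $\widetilde u_N:=p_+'$ to its right. Elsewhere let $\widetilde u_N:=u_N$. The $L^1$ error is $O(\varrho^{J+1})$, and it remains to take $J$ large.
\end{proof}

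\section{Beyond quadratic nonlinearities: multi-dimensional conservation laws}\label{sec:multi}

We close with the scalar conservation law
\begin{equation}\label{eq:multi}
\partial_tu+\dv F(u)=0,\qquad x\in\T^d,\qquad F\in C^\infty(\R;\R^d),
\end{equation}
and its second-order SV approximation, cf.\ \cite{CDT93},
\begin{equation}\label{eq:multiSV}
\partial_tu_N+\dv\Pi_NF(u_N)=\eps\Delta(I-\cR)u_N,\qquad u_N(\cdot,0)=\Pi_Nu_0 .
\end{equation}
Here $\Pi_N$ is the tensor-product Fourier projection or interpolant, and $\cR$ has the symbol $\chi(|k|/m)$. The parameters are
\[
\eps=N^{\alpha-1},\qquad m=N^\theta,\qquad 0<\alpha<1,\qquad 0<2\theta<1-\alpha .
\]
Thus $\nu:=\eps m^2$ is a negative power of $N$.

We assume that $F$ is \emph{genuinely nonlinear}: for every bounded interval $I$ there are $C,\gamma_0>0$ such that
\begin{equation}\label{eq:GN}
\big|\{c\in I:\ |\xi_0+F'(c)\cdot\xi|<\delta\}\big|\le C\delta^{\gamma_0}\qquad\text{for all }\delta>0,\ \ \xi_0^2+|\xi|^2=1 .
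\end{equation}
There is no primitive to use as a weight. In its place we use the comparison principle and Silvestre's local oscillation estimate \cite{Sil19}, in the following form. Assume \eqref{eq:GN}, let $u$ be an entropy solution in a space-time ball $B_{2\varrho}$ with values in $I$, and let $c\in I$. Then
\begin{equation}\label{eq:silvestre}
\|(u-c)_\pm\|_{L^\infty(B_\varrho)}\le C\,\|(u-c)_\pm\|_{L^1(B_{2\varrho})}^{\gamma_1},
\end{equation}
where $C$ and $\gamma_1>0$ do not depend on $u$.

\begin{theorem}[{\bf Spectral convergence along regular characteristics}]\label{thm:multi}
Assume \eqref{eq:GN}, and let $u$ be the entropy solution of \eqref{eq:multi} with $u_0\in C^\infty(\T^d)$. Suppose that $u$ is smooth in a neighborhood of the characteristic segment
\[
x(t)=y+tF'(u_0(y)),\qquad 0\le t\le t_0 .
\]
Then there is $\varrho_0>0$ such that the SV solution \eqref{eq:multiSV} satisfies, for all $s,j\ge0$ and large $N$,
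\[
|\nabla^j(u_N-u)(x,t)|\le C_{s,j}N^{-s},\qquad |x-x(t)|\le\varrho_0,\quad 0\le t\le t_0 .
\]
\end{theorem}

\begin{proof}
\emph{Step 1. Boundedness.} Consider times at which $|u_N|\le\|u_0\|_\infty+1$. The proof of lemma \ref{lem:reg} applies with $\ell=\eps$ and $L=\log^dN$, since $\|\nabla^jF(U)\|_\infty\le C_j\|\nabla^jU\|_\infty$ for bounded $U$. It gives $\|\nabla^ju_N\|_\infty\le C_j\eps^{-j}$, and
\begin{equation}\label{eq:visc}
\partial_tu_N+\dv F(u_N)-\eps\Delta u_N=-\eps\Delta\cR u_N+\text{negligible terms}.
\end{equation}
The right side is bounded in absolute value by $C_3\nu$. By the maximum principle and continuity, these bounds hold on $[0,t_0+1]$ for large $N$.

\emph{Step 2. Uniform convergence where $u$ is smooth.} For $\delta>0$, let $u^\delta$ be the entropy solution with data $u_0+\delta$. Let $u_N^\delta$ have the same data and solve
\[
\partial_tu_N^\delta+\dv F(u_N^\delta)-\eps\Delta u_N^\delta=C_3\nu .
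\]
By $L^1$ stability and the vanishing viscosity theorem \cite{Kru70}, $u_N^\delta\to u^\delta$ in $C([0,t_0+1];L^1)$.

Since $u_0$ is Lipschitz, there is $c_3>0$ such that $u_N(x,0)\le u_0(x+z)+\delta$ for $|z|\le c_3\delta$ and large $N$. The comparison principle gives $u_N(x,t)\le u_N^\delta(x+z,t)$.

Let $u$ be smooth near the closure of a space-time ball $B_{2\varrho}\subset\{0<t<t_0+1\}$. Averaging in $z$, we find for small $\delta$
\[
\limsup_{N\to\infty}\ \sup_{B_{\varrho/2}}u_N\le\operatorname*{ess\,sup}_{B_\varrho}u^\delta .
\]
As $\delta\to0$ we have $u^\delta\to u$ in $L^1$. Applying \eqref{eq:silvestre} to $u^\delta$ with $c=\sup_{B_{2\varrho}}u$, we see that the left side is at most $\sup_{B_{2\varrho}}u$. The lower bound is symmetric. Near $t=0$ the solutions $u^\delta$ are classical and converge uniformly, so \eqref{eq:silvestre} is not needed there. Since $\varrho$ is arbitrary, $u_N\to u$ uniformly in a neighborhood of the segment.

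\emph{Step 3. Gain of arbitrary powers.} Let $b$ be a smooth function on $\T^d\times[0,t_0]$ which equals $u$ near the segment, and let $v:=u_N-b$. The term $\eps\Delta(I-\cR)b$ is negligible. Near the segment, \eqref{eq:visc} and Kato's inequality therefore give
\begin{equation}\label{eq:kato}
\partial_t|v|+\dv(A|v|)\le\eps\Delta|v|+|\eps\Delta\cR v|+\text{negligible terms},
\end{equation}
where $A:=\int_0^1F'(u+\vartheta v)\,d\vartheta$. Put $z:=x-x(t)$. Since $u=u_0(y)$ on the segment,
\[
|A-F'(u_0(y))|\le C_4(|z|+|v|).
\]
Fix a small $\varrho>0$ and consider the nested tubes
\[
\mathcal T_a(t):=\{x:\ |z|\le a\varrho\,e^{-2C_4t}\},\qquad X(a):=\sup_{t\le t_0}\int_{\mathcal T_a(t)}|v|\,dx,\qquad 1\le a\le2 .
\]
By Step 2, $|v|\le|z|$ on $\mathcal T_2\setminus\mathcal T_1$ for large $N$.

Given $1\le a<a'\le2$, let $\zeta$ be smooth and nonincreasing, equal to $1$ on $[0,a]$ and to $0$ beyond $(a+a')/2$. The function $W:=\zeta(e^{2C_4t}|z|/\varrho)$ then satisfies $W_t+A\cdot\nabla W\le0$. The kernel of $\eps\Delta\cR$ has $L^1$ norm $C\nu$, and its tail beyond any fixed distance is negligible. Integrating \eqref{eq:kato} against $W$, and using $\eps\le\nu$, we obtain
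\[
X(a)\le C_{a,a'}\,\nu\,X(a')+\text{negligible terms}.
\]
We iterate over $n$ equal steps from $a=2$ down to $a=1$. This gives $X(1)\le C_n\nu^n$ for every $n$, so $X(1)$ is negligible. Interpolation with the bounds $\|\nabla^jv\|_\infty\le C_j\eps^{-j}$ completes the proof.
\end{proof}

\begin{remark}
Theorem \ref{thm:multi} places no restriction on the singularities of $u$ away from the segment. For a general flux, some characteristics may leave a shock tangentially, and the theorem says nothing about the points which they reach.
\end{remark}

\end{document}
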